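\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\lsup}[1]{{}^{#1}}
\DeclareMathOperator{\mexp}{\mathsf{e}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GL}{GL}

\numberwithin{equation}{section}
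\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{propn}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{hyp}[equation]{Hypothesis}
\newtheorem{defn}[equation]{Definition}

\title[Local character expansion at good primes]
{The local character expansion near a semisimple element,
in good residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the local character expansion of an irreducible
representation $\pi$ of a reductive $p$-adic group, about a semisimple
element $\gamma$, holds at all depths exceeding both the depth of $\pi$
and the singular depth of $\gamma$. We do this for tame $\gamma$ whenever
$p$ is pretty good, and for all $\gamma$ in general linear groups and,
when $p$ is odd, in classical groups. In particular, the
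Hales--Moy--Prasad conjecture holds for tame groups at every pretty good
prime. For split adjoint groups, we show that it fails at every bad prime.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $k$ be a nonarchimedean local field of residue characteristic $p$, and
$G$ the group of rational points of a connected reductive $k$-group. Let
$\pi$ be an irreducible admissible representation of $G$, with character
$\Theta_\pi$ and depth $\rho(\pi)$. Take a semisimple $\gamma\in G$, and
write $\fm$ for the Lie algebra of its centralizer. In characteristic
zero, Howe \cite{Howe} and Harish-Chandra \cite{Queens} proved that
\begin{equation}\label{LCE}
\Theta_\pi(\gamma\mexp(Y))=\sum_\OO c_\OO\,\hat\mu_\OO(Y)
\end{equation}
for all sufficiently small regular semisimple $Y\in\fm$. The functions
$\hat\mu_\OO$ are the Fourier transforms of the nilpotent orbital
integrals on $\fm^*$, and $\mexp$ is the exponential or a replacement for
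it. We ask for which $r$ the identity holds on the Moy--Prasad domain
$\fm_r$.

For $\gamma=1$, Hales, Moy, and Prasad conjectured that every
$r>\rho(\pi)$ will do \cite{MP1}. Following work of Waldspurger
\cite{Wald}, DeBacker \cite{Homogeneity} proved this under hypotheses that
involve $\mathfrak{sl}_2$-triples over the residue field and require $p$ to
be large for the root system. Adler and Korman \cite[\S12]{AK} deduced
\eqref{LCE} for tame $\gamma$ and $r>\max\{\rho(\pi),2s(\gamma)\}$, where
$s(\gamma)$ is the singular depth. They asked for the range
\begin{equation}\label{range}
r>\max\{\rho(\pi),s(\gamma)\}.
\end{equation}
Spice \cite{Spice1,Spice2} has since obtained explicit expansions of
Kim--Murnaghan type about tame semisimple elements, and for large $p$ the
removal of the factor $2$ should be credited to that work. All of these
expansions rest on DeBacker's homogeneity results, and share their
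restriction on $p$. For regular $\gamma$, Meyer and Solleveld \cite{MS}
give explicit neighborhoods of constancy for every $p$.

The most that one could hope for is that \eqref{LCE} holds in the range
\eqref{range} for all $G$, $p$, and $\gamma$. We prove three results about
this statement.
\begin{itemize}
\item It is true if $G$ and $\gamma$ are tame and $p$ is pretty good
(Theorem~\ref{thm:main}). Very good primes are pretty good, so this
includes all odd $p$ in types $B$, $C$, $D$, and all $p\ge7$ in type
$E_8$. The main step is to extend DeBacker's homogeneity theorem to these
primes (Theorem~\ref{thm:homog}).
\item It is true for \emph{every} semisimple $\gamma$, however wildly
ramified, if $G=\GL_n(k)$, or if $p$ is odd and $G$ is a symplectic,
special orthogonal, or unitary group (Theorem~\ref{thm:wild}). Wild
ramification even improves the bound in terms of $\rho(\pi)$.
\item It is false, already for $\gamma=1$ and $\rho(\pi)=0$, whenever $k$
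has characteristic zero, $G$ is split, simple, and adjoint, and $p$ is bad
(Theorem~\ref{thm:bad}).
\end{itemize}
Thus, for a split adjoint simple group not of type $A$ in characteristic
zero, the Hales--Moy--Prasad conjecture holds if and only if $p$ is good.
The first two results allow $k$ to have characteristic $p$, and we
construct the map $\mexp$ rather than assume that it exists. For
nonconnected groups, see Remark~\ref{rmk:nonconn}.

We do not treat wild elements of other groups. (For the exceptional types
in good characteristic, this leaves $E_6,E_7$ at $p=5$ and $E_7,E_8$ at
$p=7$.) Nor do we treat primes that are good but not pretty good, as for
$\mathrm{SL}_p$, where DeBacker's parametrization of nilpotent orbits is
known to fail \cite{Tsai}.

Our proof of homogeneity follows DeBacker's plan: descent and recovery
\cite{Homogeneity}, and comparison of cosets along geodesics
\cite{Param}, which we arrange much as Tsai does in \cite{Tsai}. In place
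of $\mathfrak{sl}_2$-triples we use associated cocharacters
\cite{Jantzen,Premet,McNinch}, applied to the description of Moy--Prasad
quotients by graded Lie algebras \cite{RY,Fintzen}. The shift $\delta$ in
\S\ref{sec:wild} is familiar from the tame corestriction of Bushnell and
Kutzko \cite{BK}.

\section{Notation and conventions}\label{sec:notation}

Let $\nu$ be the valuation of $k$, extended to algebraic extensions. Let
$\varpi$ be a uniformizer and $\ff$ the residue field. Fix a character
$\psi$ of $k$ that is trivial on the prime ideal but not on the ring of
integers. Algebraic groups are printed in bold, their groups of rational
points in italic, and their Lie algebras in gothic. We write $U\cdot X$
for the coadjoint action of a Lie algebra, and $V(\lambda,i)$ for the
weight spaces of a cocharacter $\lambda$ on $V$. The characteristic
function of a set $C$ is $[C]$.

A connected reductive group is \emph{tame} if it splits over a tamely
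ramified extension. Let $\BB(G)$ be the extended building, and
$\cA(S)$ the apartment of a maximal split torus $\bS$. We use the
Moy--Prasad filtrations $G_{x,t}$, $\fg_{x,t}$, and $\fg^*_{x,t}$, indexed
by $\nu$ as in \cite{AK}. Thus $\fg^*_{x,(-t)+}$ is the $\psi$-annihilator
of $\fg_{x,t}$. Passing from $x\in\cA(S)$ to $x+\epsilon\lambda$ raises the
depth of a vector of $\lambda$-weight $i$ by $\epsilon i$. Put
$\fg_t=\bigcup_x\fg_{x,t}$, and define $G_t$ likewise. For tame groups we
need the following standard facts \cite{Adler,KP,Prasad}.

\begin{enumerate}
\item[(M1)] For $t,u>0$, we have $[G_{x,t},G_{x,u}]\subset G_{x,t+u}$, and
there is the Moy--Prasad isomorphism
$G_{x,t}/G_{x,t+}\cong\fg_{x,t}/\fg_{x,t+}$. If $g$ corresponds to $U$ and
$X\in\fg^*_{x,a}$, then $\lsup{g}X\equiv X+U\cdot X$ modulo
$\fg^*_{x,(a+t)+}$. The same holds on $\fg$.
\item[(M2)] For $E/k$ tame and Galois, $\BB(G)$ is the set of Galois-fixed
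points of the building over $E$. The filtrations over $k$ are induced by
those over $E$, and the filtration of $\fg\otimes E$ is the tensor product
filtration.
\item[(M3)] The depth of a vector is a concave function on $\BB(G)$. For
$(y,u)$ near $(x,t)$, we have
$\fg_{x,t+}\subset\fg_{y,u+}\subset\fg_{y,u}\subset\fg_{x,t}$, and
similarly for $\fg^*$ and $G$.
\item[(M4)] If $t>\rho(\pi)$ and $\pi$ contains the character of $G_{x,t}$
defined by $X\in\fg^*_{x,-t}$, then $X+\fg^*_{x,(-t)+}$ contains a
nilpotent element \cite{MP1,MP2}.
\end{enumerate}

A \emph{generalized function} is a linear form on locally constant,
compactly supported measures. An example is $\Theta_\pi(f)=\tr\pi(f)$,
which is a locally constant function on the regular semisimple set
\cite[\S13]{AK}. We write $e_K$ for the Haar probability measure on a
compact group $K$, and $gf$ for the left translate of a measure $f$ by $g$.

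For semisimple $\gamma\in G$, let $\bM$ be its centralizer, and let
$s(\gamma)$ be the maximum of $0$ and the numbers $\nu(\alpha-1)$, where
$\alpha\ne1$ runs over the eigenvalues of $\Ad(\gamma)$. We call $\gamma$
\emph{tame} if it lies in a tame maximal torus. In \eqref{LCE}, $\OO$ runs
over the nilpotent $M^\circ$-orbits in $\fm^*$.

\section{Hypotheses}\label{sec:hyp}

\begin{hyp}\label{hyp}
The connected reductive group $\bG$ is tame, and $p$ is \emph{pretty good}
for it. That is, for every set $\Phi'$ of absolute roots, the groups
$X^*(\bT)/\Z\Phi'$ and $X_*(\bT)/\Z\Phi'^\vee$ have no $p$-torsion.
\end{hyp}

The notion is Herpel's \cite{Herpel}. It is equivalent to asking that $p$
be good and that the condition hold for the set of all roots. It holds for
very good primes and, for $\GL_n$, for all primes. It is inherited by
connected centralizers of semisimple elements. We record two consequences.

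\begin{lem}\label{lem:form}
Suppose that $\bG$ is split and satisfies Hypothesis~\ref{hyp}. Then there
is a central isogeny $\bG'\to\bG$ of degree prime to $p$ such that $\bG'$
has simply connected derived group, and such that the Chevalley model of
$\bG'$ has a representation $\iota$ whose trace form is nondegenerate
modulo $p$.
\end{lem}

\begin{proof}
Let $\bG'$ be the quotient of $\bG_{\mathrm{sc}}\times Z(\bG)^\circ$ by the
$p$-part of the kernel of its map to $\bG$. Its derived group is
$\bG_{\mathrm{sc}}$, since $X_*(\bT)/\Z\Phi^\vee$ has no $p$-torsion. For
each simple factor, take the standard representation in the classical
types and the adjoint one otherwise. These extend to $\bG'$, because their
highest weights do. Let $B$ be the trace form of their sum, reduced modulo
$p$.

The Dynkin indices and the ratios of squared root lengths involve only bad
primes. So, in a Chevalley basis, $u_\alpha=B(X_\alpha,X_{-\alpha})$ is
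nonzero, and $B(H_\alpha,\cdot)=u_\alpha\,d\alpha$ on the Cartan
subalgebra. The simple roots are independent modulo $p$. Hence the radical
of $B$ lies in the Cartan subalgebra and meets the span of the coroots
trivially. We may therefore choose characters $\chi_j$ of $\bG'$ whose
differentials restrict to a basis of the dual of the radical. Adding them
to the representation adds $\sum d\chi_j^2$ to $B$, and makes it
nondegenerate.
\end{proof}

The next construction adapts those of \cite{BR} and
\cite[Appendix~C]{BKV}.

\begin{propn}\label{prop:exp}
Under Hypothesis~\ref{hyp}, there is a $G$-equivariant bijection
$\mexp\colon\fg_{0+}\to G_{0+}$ with the following properties. For all
$x\in\BB(G)$ and $t,u>0$, it maps $\fg_{x,t}$ onto $G_{x,t}$, it induces
the Moy--Prasad isomorphism, and
\[
\mexp(X)\mexp(Y)\in\mexp(X+Y)\,G_{x,t+u}
\qquad(X\in\fg_{x,t},\ Y\in\fg_{x,u}).
\]
\end{propn}

\begin{proof}
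Let $E/k$ be a tame Galois splitting field, and apply
Lemma~\ref{lem:form} over $E$. The isogeny identifies $\bG'(E)_{0+}$ with
$\bG(E)_{0+}$, compatibly with filtrations. For $g$ in this set, define
$\ell_E(g)\in\bG$'s Lie algebra $\fg(E)$ by
\[
\tr\bigl(d\iota(\ell_E(g))\,d\iota(X)\bigr)
=\tr\bigl((\iota(g)-1)\,d\iota(X)\bigr)\qquad(X\in\fg(E)).
\]
A point $x$ defines a norm on the space of $\iota$. If
$g\in\bG(E)_{x,t}$ corresponds to $U\in\fg(E)_{x,t}$, then
$\iota(g)-1\equiv d\iota(U)$ modulo operators of depth greater than $t$;
it suffices to check this on a torus and on root groups. The trace form
identifies $\fg(E)_{x,t}$ with $\fg(E)^*_{x,t}$. So $\ell_E$ respects the
filtrations and induces the Moy--Prasad isomorphism. Expanding
$\iota(gh)-1$ shows that
\[
\ell_E(gh)\equiv\ell_E(g)+\ell_E(h)\bmod\fg(E)_{x,t+u}
\qquad(g\in\bG(E)_{x,t},\ h\in\bG(E)_{x,u}).
\]
Choose an integral $c\in E$ of trace $1$, and put
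$\ell(g)=\tr_{E/k}(c\,\ell_E(g))$ for $g\in G_{0+}$. Then $\ell$ is
$G$-equivariant and has the same properties over $k$. By successive
approximation, it maps $G_{x,t}$ bijectively to $\fg_{x,t}$, and cosets of
deeper terms of the filtration onto cosets.

It remains to see that the inverses agree on $\fg_{x,t}\cap\fg_{y,t}$. An
element of this intersection has a unique preimage $g_z\in G_{z,t}$ for
each $z\in[x,y]$. By (M3), $g_z$ is locally constant in $z$, so
$g_x=g_y$. Take $\mexp=\ell^{-1}$.
\end{proof}

We fix any such map $\mexp$.

\section{Nilpotent orbits and Moy--Prasad cosets}\label{sec:cosets}

In this section and the next, $\bH$ satisfies Hypothesis~\ref{hyp}.

\subsection*{Associated cocharacters}
By Lemma~\ref{lem:form}, a group with the root datum of $\bH$, over an
algebraically closed field of characteristic $0$ or $p$, is standard in the
sense of \cite[\S2.2]{McNinch}. In particular $\fh\cong\fh^*$
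equivariantly, and this isomorphism may be chosen over $k$. We may thus
state the following results for $\fh^*$; see \cite[\S5]{Jantzen},
\cite[\S2]{Premet}, and \cite[\S\S2--3]{McNinch}. Over such a field, let
$X\in\fh^*$ be nilpotent, with centralizer $C$.

\begin{enumerate}
\item[(N1)] The scheme $C$ is smooth, so the tangent space to the orbit of
$X$ is $\fh\cdot X$. The orbit is stable under nonzero scalars.
\item[(N2)] There are cocharacters \emph{associated} to $X$, and $R_u(C)$
permutes them transitively. Let $\lambda$ be one, with centralizer
$Z(\lambda)$ and parabolic subgroup $P_\lambda$. Then
$X\in\fh^*(\lambda,2)$, and $\lambda$ is optimal for $X$ in the sense of
Kempf \cite{Kempf}. The group $C\cap Z(\lambda)$ is a reductive complement
to $R_u(C)=C\cap R_u(P_\lambda)$. Finally,
$\fh(\lambda,i)\cdot X=\fh^*(\lambda,i+2)$ for $i\ge-1$.
\item[(N3)] The set of cocharacters of a maximal torus that are associated
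to some nilpotent element depends only on the root datum. Such a $\lambda$
is associated exactly to the points of the open $Z(\lambda)$-orbit in
$\fh^*(\lambda,2)$.
\end{enumerate}

Over $k$, there are finitely many nilpotent $H$-orbits $\OO$ in $\fh^*$,
and each carries an invariant Radon measure $\mu_\OO$
\cite{Rao,McNinch}. Its Fourier transform is a locally constant function
on the regular semisimple set \cite[Theorem~A.1.2]{AD}.

Two $k$-rational cocharacters associated to the same $X\in\fh^*$ are
conjugate under the centralizer of $X$ in $H$. Indeed, the conjugating
element given by (N2) is the unique element of $R_u(P_\lambda)$ that carries
one Levi $k$-subgroup of $P_\lambda$ to another, so it is rational.

\subsection*{Reduction}
Let $x\in\cA(S)$. Choose a maximal $k$-torus $\bT\supset\bS$ that splits
over a tame Galois extension $E$ and whose apartment contains $\cA(S)$.
Fix a Chevalley basis over $E$, which provides an origin for that
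apartment, and fix a uniformizer of $E$. Let $\bar H\supset\bar T$ be the
group over $\bar\ff$ with the same root datum.

Write $X\in\fh^*_{x,a}$ as $\sum c_iw_i$ in the dual basis, where $w_i$ has
weight $\alpha_i$ (a root or zero). Put
\[
\bar X=\bar X_x=\sum_{\nu(c_i)+\alpha_i(x)=a}\mathrm{ac}(c_i)\,\bar w_i
\ \in\ \bar\fh^*,
\]
where $\mathrm{ac}$ is the angular component. The same recipe applies to
$\fh$, and it respects the action of $\fh$ on $\fh^*$. The reductive
quotient at $x$ over $E$ becomes the subgroup $\bar H_x$ generated by
$\bar T$ and the root groups with $\alpha(x)\in\nu(E\mult)$.%
\def\mult{^\times}
Other choices change $\bar X$ only by a conjugation and a scalar. The
conjugation can be taken to fix any cocharacter that lies in both tori.

Put $d(X)=\dim\bar H\bar X$. Call $X+\fh^*_{x,a+}$ \emph{degenerate} if
$\bar X$ is nilpotent. A coset that contains a nilpotent element is
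degenerate, as one sees in the representation $\iota$. The converse will
follow from Proposition~\ref{prop:lift}.

By (M2), $\bar\fh$ is obtained from
$\gr_x\fh=\bigoplus_t\fh_{x,t}/\fh_{x,t+}$ by extending scalars along
$\mathrm{ac}\colon\gr k\to\bar\ff$, and likewise for $\bar\fh^*$. Every
graded module over the graded field $\gr k$ is free. Applying this to the
cokernel of $U\mapsto U\cdot X$ gives:
\begin{equation}\label{solve}
\parbox{.84\textwidth}{if $X\in\fh^*_{x,a}$, $Y\in\fh^*_{x,b}$, and
$\bar Y\in\bar\fh\cdot\bar X$, then $Y\equiv U\cdot X$ modulo
$\fh^*_{x,b+}$ for some $U\in\fh_{x,b-a}$.}
\end{equation}

\begin{lem}\label{lem:slice}
Let $x\in\cA(S)$, $\eta\in X_*(\bS)$, and $X,X_0\in\fh^*_{x,a}$. Suppose
that $X_0$ has $\eta$-weight $n$, that all weights of $\bar X-\bar X_0$
exceed $n$, and that $\bar X$ is nilpotent. Then $d(X)\ge d(X_0)$. If
equality holds, then $X+\fh^*_{x,a+}$ and $X_0+\fh^*_{x,a+}$ are conjugate
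under $H_{x,0}$.
\end{lem}

\begin{proof}
The curve $c(\tau)=\tau^{-n}\eta(\tau)\bar X$ lies in the orbit of $\bar X$
for $\tau\neq0$, and $c(0)=\bar X_0$. This gives the inequality. In case
of equality, the whole curve lies in the orbit of $\bar X_0$.

Suppose so, and suppose $\bar X\ne\bar X_0$. Let $n+j$ be the least weight
in $\bar X-\bar X_0$, and $Y$ the component of $X$ of that weight. Then
$\bar Y$ is the leading coefficient of $c(\tau)-c(0)$, so it is tangent to
the orbit at $\bar X_0$. By (N1) and \eqref{solve},
$Y\equiv U\cdot X_0$ for some $U\in\fh_{x,0}$, which we may take to have
weight $j$.

Put $y=x+\epsilon\eta$, with $\epsilon>0$ small. Then
$g=\mexp(-U)\in H_{y,\epsilon j}\subset H_{x,0}$. By (M1) at $y$, the
element $\lsup{g}X-X_0$ has depth greater than $a+\epsilon(n+j)$ at $y$. So
all weights of its reduction at $x$ exceed $n+j$. Repeating this finitely
many times, we reach $\bar X=\bar X_0$.
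\end{proof}

\begin{defn}
A triple $(x,\lambda,X)$ is \emph{adapted}, of depth $a$, if for some $\bS$
we have $x\in\cA(S)$, $\lambda\in X_*(\bS)$, and
$X\in\fh^*_{x,a}\cap\fh^*(\lambda,2)$, and if $\lambda$ is associated to
$\bar X$.
\end{defn}

For such a triple, $X$ is nilpotent. Moreover, $\fh(\lambda,0)\cdot
X=\fh^*(\lambda,2)$, since this holds after reduction. By (N3), $\lambda$ is
also associated to $X$.

\begin{propn}\label{prop:lift}
Every degenerate coset $X+\fh^*_{x,a+}$ is $H_{x,0}$-conjugate to a coset
$X_0+\fh^*_{x,a+}$ with $(x,\lambda,X_0)$ adapted for some $\lambda$.
\end{propn}

\begin{proof}
If $\bar X=0$, take $\lambda=0$ and $X_0=0$. Assume that $\bar X\ne0$.

We first find a cocharacter of $\bar H_x$ that is associated to $\bar X$.
Let $\bar H\times\mathbb G_m$ act on $\bar\fh^*$, the second factor by
scalars, and let $N$ be the stabilizer of $\bar X$. Let
$D\subset\bar T\times\mathbb G_m$ be the diagonalizable subgroup scheme
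whose character group is the image of
\[
X^*(\bT)\oplus\Z\longrightarrow\R/\nu(E^\times),\qquad
(\chi,n)\longmapsto\chi(x)-na .
\]
It need not be smooth. By construction $D\subset N$, and the connected
centralizer of $D$ in $\bar H$ is $\bar H_x$.

Let $C$ be the centralizer of $\bar X$, let $\mu$ be associated to $\bar X$,
and put $\tilde\mu(\tau)=(\mu(\tau),\tau^{-2})$. The group $N$ is an
extension of $\mathbb G_m$ by $C$, so it is smooth, and
$N=C\,\tilde\mu(\mathbb G_m)$. By (N2), the solvable group
$N'=R_u(C)\,\tilde\mu(\mathbb G_m)$ is normal in $N$, and $N$ acts trivially
on $N'/R_u(C)\cong\mathbb G_m$. As $D$ is linearly reductive, its centralizer
in $N'$ is smooth, with Lie algebra $(\Lie N')^D$ \cite[A.8.10]{CGP}, and
this Lie algebra maps onto $\Lie(N'/R_u(C))$. The centralizer therefore
contains a maximal torus of $N'$, that is, an $R_u(C)$-conjugate of
$\tilde\mu(\mathbb G_m)$. After conjugating $\mu$, we may assume that it
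takes values in $\bar H_x$.

Next we address rationality. Use a Galois-invariant length function on
cocharacters. As $\mu$ is optimal for $\bar X$ in $\bar H$, it is optimal
in $\bar H_x$. By \cite{Kempf}, the optimal cocharacters of $\bar H_x$
whose least weight on $\bar X$ is $2$ form one orbit under the unipotent
radical of their common parabolic subgroup. They thus define a single germ
of a ray from $x$ in the building over the maximal unramified extension
$E^{\mathrm{un}}$. The group $\Gal(E^{\mathrm{un}}/k)$ fixes $x$ and $X$, so
it fixes this germ. By (M2), the germ lies in $\BB(G')$ for $G'=H$; that
is, after changing $\bS$, it is $\epsilon\mapsto x+\epsilon\lambda$ with
$\lambda\in X_*(\bS)\otimes\R$.

Computing reductions with the new torus, we have $\lambda=\lsup{v}\mu$ for
some $v\in R_u(P_\mu)$. In particular, $\lambda\in X_*(\bS)$. The
$\lambda$-weights of $\bar X$ are at least $2$, and its component of weight
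$2$ is $v\bar X$, to which $\lambda$ is associated. Let $X_0$ be the
component of $X$ of weight $2$. Then $(x,\lambda,X_0)$ is adapted and
$d(X_0)=d(X)$. Now apply Lemma~\ref{lem:slice}.
\end{proof}

\begin{lem}\label{lem:convex}
If $(x,\lambda,X)$ and $(y,\lambda,X)$ are adapted of depth $a$, then so is
$(z,\lambda,X)$ for each $z\in[x,y]$.
\end{lem}

\begin{proof}
Both points lie in the building of the Levi subgroup $Z(\lambda)$, hence in
an apartment $\cA(S)$ with $\lambda\in X_*(\bS)$. Choose $\eta\in X_*(\bS)$
with the same sign as $y-x$ on every root. For $z$ in the open segment,
$X\in\fh^*_{z,a}$, and the formula for the reduction gives
\[
\bar X_z=\lim_{\tau\to0}\eta(\tau)\bar X_x
=\lim_{\tau\to\infty}\eta(\tau)\bar X_y .
\]
The open orbit in $\bar\fh^*(\lambda,2)$ has reductive stabilizers, so it is
affine. Its complement is therefore the zero set of one polynomial $F$.
This polynomial is semi-invariant, say $F(\eta(\tau)w)=\tau^mF(w)$. Since
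$F(\bar X_x)$ and $F(\bar X_y)$ are nonzero, the two limits force $m\ge0$ and
$m\le0$. Hence $F(\bar X_z)=F(\bar X_x)\ne0$.
\end{proof}

\section{Homogeneity}

Fix $a\in\R$. Let $\DD_a$ be the span of the functions $[X+\fh^*_{x,a+}]$,
for $x\in\BB(H)$ and $X\in\fh^*$. Let $\widetilde J_a$ be the space of
$H$-invariant linear forms on $\DD_a$ that vanish on $[X+\fh^*_{x,a+}]$
whenever, for some $b\le a$, we have $X\in\fh^*_{x,b}$ and $X+\fh^*_{x,b+}$
is nondegenerate. For large $p$, the following is part of
\cite[Theorem~2.1.5]{Homogeneity}.

\begin{thm}\label{thm:homog}
Under Hypothesis~\ref{hyp}, the restrictions to $\DD_a$ of the nilpotent
orbital integrals form a basis of $\widetilde J_a$.
\end{thm}

\begin{proof}
Each $\mu_\OO$ lies in $\widetilde J_a$. These finitely many measures are
independent on $C_c^\infty(\fh^*)$, which is the increasing union of the
spaces $\DD_{a+n\nu(\varpi)}$. So they are independent on one of these
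spaces. Dilation by $\varpi^n$ permutes them up to scalars, so they are
independent on $\DD_a$. It remains to bound $\dim\widetilde J_a$ by the
number of orbits.

For $\mathcal T\in\widetilde J_a$, write
$\langle x,X\rangle=\mathcal T([X+\fh^*_{x,a+}])$. For each orbit $\OO$ that
contains the last entry of an adapted triple of depth $a$, fix one such
triple $(x_\OO,\lambda_\OO,X_\OO)$. Suppose that all
$\langle x_\OO,X_\OO\rangle$ vanish. We must show that $\mathcal T=0$.

\emph{Step 1: $\langle x,X\rangle=0$ whenever $X\in\fh^*_{x,a}$.}
This is given for nondegenerate cosets. For degenerate ones we use
descending induction on $d=d(X)$. By Proposition~\ref{prop:lift}, we may
assume that $(x,\lambda,X)$ is adapted. The triple fixed for the orbit of
$X$ is conjugate to some $(y,\lambda',X)$. Both $\lambda$ and $\lambda'$ are
associated to $X$, so we may also assume that $\lambda'=\lambda$. Then
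$\langle y,X\rangle=0$. By Lemma~\ref{lem:convex}, for every $z\in[x,y]$ the
reduction $\bar X_z$ has an orbit of dimension $d$.

Let $z'\neq z$ be a point of $[x,y]$ close to $z$. In an apartment
containing the segment, choose a cocharacter $\eta$ with the signs of
$z'-z$ on the roots. Let $X_0$ be the component of $X$ of $\eta$-weight
zero. Its reduction at $z$ is $\bar X_{z'}$, so $d(X_0)=d$. The set
$X+\fh^*_{z',a+}$ is the union of those cosets $X'+\fh^*_{z,a+}$ in
$\fh^*_{z,a}$ for which $\bar X'-\bar X_0$ has only positive weights. By
Lemma~\ref{lem:slice}, each of these is nondegenerate, or has $d(X')>d$, or
is conjugate to $X_0+\fh^*_{z,a+}$. The coset of $X$ is of the last kind,
and those of the first two kinds contribute nothing. Thus
$\langle z',X\rangle$ is a positive multiple of $\langle z,X\rangle$. The
segment is connected, so $\langle x,X\rangle=0$.

\emph{Step 2: $\mathcal T=0$.}
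Otherwise, consider the numbers $b\le a$ such that $\langle x,X\rangle\ne0$
for some $x$ and some $X\in\fh^*_{x,b}$. Their supremum $b$ is attained.
Indeed, take triples $(x_n,X_n,b_n)$ with $b_n\to b$. After conjugating and
passing to a subsequence, we have $x_n\to x$. By (M3), for large $n$ the set
$X_n+\fh^*_{x_n,a+}$ is a union of $\fh^*_{x,a+}$-cosets in $\fh^*_{x,b}$.

So let $X\in\fh^*_{x,b}$ satisfy $\langle x,X\rangle\neq0$. By Step 1,
$b<a$. The coset $X+\fh^*_{x,b+}$ is degenerate, so we may assume that it
contains an $X_0$ with $(x,\lambda,X_0)$ adapted of depth $b$. Let
$Y\in\fh^*_{x,a}$ have positive $\lambda$-weights. By (N2) and
\eqref{solve}, $Y\equiv U\cdot X$ modulo $\fh^*_{x,a+}$ for some
$U\in\fh_{x,a-b}$. Conjugating by $\mexp(U)$ shows that
$\langle x,X+Y\rangle=\langle x,X\rangle$. For $y=x+\epsilon\lambda$ with
$\epsilon>0$ small, these $Y$ represent $\fh^*_{y,a+}/\fh^*_{x,a+}$. Hence
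$\langle y,X\rangle\ne0$. But $X\in\fh^*_{y,b+}$, contrary to the choice of
$b$.
\end{proof}

\begin{cor}\label{cor:criterion}
Let $\vartheta$ be an $H$-invariant generalized function on $\fh_r$. Suppose
that
\[
\int_{\fh_{x,s}}\vartheta(Y+U)\,\psi(X(U))\,dU=0
\]
for all $x\in\BB(H)$, $s\ge r$, $Y\in\fh_{x,r}$, and $X\in\fh^*_{x,-s}$ with
$X+\fh^*_{x,(-s)+}$ nondegenerate. Then $\vartheta$ is a unique linear
combination of the $\hat\mu_\OO$.
\end{cor}

\begin{proof}
The Fourier transform maps $\DD_{-r}$ onto
$\sum_xC_c^\infty(\fh_{x,r})=C_c^\infty(\fh_r)$. It takes
$[X+\fh^*_{x,(-r)+}]$ to a multiple of $(\psi\circ X)[\fh_{x,r}]$. Cutting
$\fh_{x,r}$ into cosets of $\fh_{x,s}$, we see that
$f\mapsto\vartheta(\hat f)$ belongs to $\widetilde J_{-r}$.
\end{proof}

\section{Harmonic analysis}\label{sec:descent}

Let $\bH$ now be a smooth closed subgroup of $\bG$, with an $\bH$-stable
decomposition $\fg=\fh\oplus\fq$. For $h\in G$, put
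$\partial_h=1-\Ad(h^{-1})$. Let $H'$ be the set of $h\in H$ for which
$\partial_h$ is invertible on $\fq$. The map $(g,h)\mapsto ghg^{-1}$ is a
submersion on $G\times H'$.

Let $\Theta$ be an invariant generalized function on an invariant open set
$\mathcal U\subset G$. Its pullback has the form $1\otimes\Theta_H$, where
$\Theta_H$ is an $H$-invariant generalized function on
$H'\cap\mathcal U$. This is Harish-Chandra's descent \cite[\S18]{Queens}.
Wherever $\Theta$ is a locally constant function, $\Theta_H$ is its
restriction.

\begin{lem}\label{lem:small}
For a test measure $f$ on $H'\cap\mathcal U$, we have
$\Theta_H(f)=\Theta(f*e_K)$ for all sufficiently small compact open
subgroups $K$ of $G$.
\end{lem}

\begin{proof}
The assertion is local. Conjugate $H'$ by a submanifold through $1$ with
tangent space $\fq$. The inverse function theorem then gives a local
analytic retraction $n$ of $G$ onto $H'$ with $\Theta=n^*\Theta_H$. For $u$
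close to $1$, the map $h\mapsto n(hu)$ is close to the identity, together
with its derivative, so it preserves $f$. Thus $n_*(f*e_K)=f$.
\end{proof}

We will need filtrations other than those of Moy and Prasad. A
\emph{filtration compatible with $H$} is a decreasing family of lattices
$\fg^t=\fh^t\oplus\fq^t$ in $\fg$, for $t\in\R$, with discrete jumps, that has
the following properties for $t,u>0$ and $a\in\R$. The sets
$G^t=\mexp(\fg^t)$ are compact open subgroups forming a neighborhood base at
$1$, and $H^t:=H\cap G^t$ equals $\mexp(\fh^t)$. Moreover,
\[
[G^t,G^u]\subset G^{t+u},\qquad(\Ad(G^t)-1)\fg^a\subset\fg^{t+a},
\]
and $\mexp(X)\mexp(Y)\in\mexp(X+Y)G^{t+u}$ for $X\in\fg^t$ and $Y\in\fg^u$,
so that $\mexp$ induces isomorphisms $\fg^t/\fg^{t+}\cong G^t/G^{t+}$.

Fix such a filtration, and a real number $\kappa\ge0$.

\begin{lem}\label{lem:conj}
Let $h\in G$ and $t>\kappa$. Suppose that $U\in\fg^{t-\kappa}$ and that
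$W=\partial_hU\in\fg^t$. Then
\[
\mexp(U)^{-1}g\,\mexp(U)\in g\,\mexp(W)\,G^{t+}
\qquad\text{for all $g\in hG^{\kappa+}$}.
\]
\end{lem}

\begin{proof}
Write $g=hv$ and $c=\mexp(U)$. Then $c_1:=h^{-1}ch=\mexp(U-W)$ lies in
$G^{t-\kappa}$, so it commutes with $v$ modulo $G^{t+}$. Also
$c\in c_1\mexp(W)G^{t+}$. Hence
$c^{-1}gc=hc_1^{-1}vc\in hv\mexp(W)G^{t+}$.
\end{proof}

\begin{defn}
An element $h\in H'$ is \emph{$\kappa$-separated} if
$\partial_h^{-1}\fq^t\subset\fq^{t-\kappa}$ for all $t$.
\end{defn}

If $h$ is $\kappa$-separated, then so is $hu$ for $u\in H^{\kappa+}$. This
follows by applying the geometric series to
$\partial_{hu}=\Ad(u^{-1})(\partial_h+\Ad(u)-1)$.

\begin{propn}\label{prop:descent}
Let $h$ be $\kappa$-separated, let $s>\kappa$, and suppose that
$hG^s\subset\mathcal U$. Let $\chi$ be a character of $G^s/G^{s+}$ that is
trivial on $\mexp(\fq^s)$. Then
\[
\Theta_H(h\,\chi e_{H^s})=\Theta(h\,\chi e_{G^s}).
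\]
\end{propn}

\begin{proof}
Let $t\ge s$, $h'\in hH^s$, and $W\in\fq^t$. Apply Lemma~\ref{lem:conj} with
$U=\partial_h^{-1}W$. Since $\mexp(U)$ normalizes $G^{t+}$ and $\Theta$ is
invariant,
\begin{equation}\label{absorb}
\Theta(h'\mexp(W)\,e_{G^{t+}})=\Theta(h'e_{G^{t+}}).
\end{equation}
Put $f=h\,\chi e_{H^s}$. The group $G^t/G^{t+}$ is the product of the images
of $H^t$ and $\mexp(\fq^t)$. So \eqref{absorb} for $t=s$ gives
$\Theta(h\,\chi e_{G^s})=\Theta(f*e_{G^{s+}})$. For $t>s$, we have
$f*e_{H^t}=f$, so \eqref{absorb} gives
$\Theta(f*e_{G^t})=\Theta(f*e_{G^{t+}})$. The jumps are discrete, so we may
pass to arbitrarily large $t$ and apply Lemma~\ref{lem:small}.
\end{proof}

\section{The Main Theorem}

Assume Hypothesis~\ref{hyp}, and let $\gamma$ be tame. Then $\bM^\circ$
contains a tame maximal torus of $\bG$, so it also satisfies
Hypothesis~\ref{hyp}. Let $\fq$ be the image of $\partial_\gamma$, so that
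$\fg=\fm\oplus\fq$. Embed $\BB(M)$ in $\BB(G)$ as in \cite[\S2]{AK}.

\begin{lem}\label{lem:tame}
Let $x\in\BB(M)$.
\begin{enumerate}
\item We have $\fg_{x,t}=\fm_{x,t}\oplus(\fq\cap\fg_{x,t})$, and this
filtration is compatible with $M$.
\item The element $\gamma$ is $s(\gamma)$-separated.
\item If $X\in\fm^*_{x,a}$ has a nondegenerate coset, then so does its
extension by zero on $\fq$, as an element of $\fg^*_{x,a}$.
\end{enumerate}
\end{lem}

\begin{proof}
Over a tame extension $E$, the point $x$ lies in the apartment of a split
maximal torus of $\bM^\circ$. This torus contains $\gamma$ and is maximal in
$\bG$. The lattice $\fg(E)_{x,t}$ is the sum of its intersections with the
weight spaces. Together with (M2), this gives the splitting in (1).
Compatibility holds because the equivariant map $\mexp$ matches the fixed
points of $\gamma$ in $\fg_{x,t}$ and in $G_{x,t}$.

On a root space in $\fq(E)$, the operator $\partial_\gamma$ is the scalar
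$1-\alpha(\gamma)^{-1}$, of valuation at most $s(\gamma)$. This gives (2).
For (3), the trace form of $\iota$ identifies $\bar\fm^*\subset\bar\fg^*$
with $\bar\fm\subset\bar\fg$, and in both algebras nilpotence is tested by
$\iota$.
\end{proof}

\begin{thm}\label{thm:main}
Suppose that $\bG$ is tame, that $p$ is pretty good for $\bG$, and that
$\gamma\in G$ is tame. Let $r>\max\{\rho(\pi),s(\gamma)\}$. Then there are
unique constants $c_\OO$ such that
\[
(\Theta_\pi)_M(\gamma\mexp(Y))=\sum_\OO c_\OO\,\hat\mu_\OO(Y)
\]
as generalized functions on $\fm_r$. In particular, \eqref{LCE} holds for all
regular semisimple $Y\in\fm_r$.
\end{thm}

\begin{proof}
For $x\in\BB(M)$ and $Y\in\fm_{x,r}$, the element $h=\gamma\mexp(Y)$ is
$s(\gamma)$-separated, and in particular lies in $M'$. The map $\mexp$ takes
cosets to cosets, and hence Haar measure to Haar measure. So the left side
defines an $M$-invariant generalized function $\vartheta$ on $\fm_r$.

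We check the condition of Corollary~\ref{cor:criterion}. Let $s\ge r$, let
$X\in\fm^*_{x,-s}$ have a nondegenerate coset, and extend $X$ by zero on
$\fq$. Let $\chi$ be the resulting character of $G_{x,s}/G_{x,s+}$. For
$U\in\fm_{x,s}$, we have
$\mexp(Y+U)\in\mexp(Y)\mexp(U)\mexp(\fm_{x,s+})$. So the integral in question
is a multiple of $(\Theta_\pi)_M(h\,\chi e_{\mexp(\fm_{x,s})})$. By
Proposition~\ref{prop:descent}, this equals
\[
\tr\bigl(\pi(h)\,\pi(\chi e_{G_{x,s}})\bigr).
\]
The second operator is the projection onto the $\chi^{-1}$-isotypic
subspace. It is zero by Lemma~\ref{lem:tame}(3) and (M4), since
$s>\rho(\pi)$.

Finally, if $Y$ is regular semisimple in $\fm$, then $\mexp(Y)$ has the same
centralizer in $M$ as $Y$, so it is regular semisimple in $M^\circ$. As
$h\in M'$, it follows that $h$ is regular semisimple in $G$. Near such $Y$,
both sides are locally constant functions.
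\end{proof}

\begin{cor}
Under Hypothesis~\ref{hyp}, the local character expansion about the identity
holds on $G_{\rho(\pi)+}$.
\end{cor}

\begin{cor}
If $\bG$ is tame and $p$ does not divide the order of its Weyl group, then
\eqref{LCE} holds in the range \eqref{range} for every semisimple $\gamma$.
\end{cor}

\begin{proof}
The prime $p$ is very good. Wild inertia acts on the characters of a maximal
torus through a $p$-subgroup of the Weyl group, so every maximal torus is
tame.
\end{proof}

\begin{rmk}
Neither bound in \eqref{range} can be lowered in general. A ramified
character of $\GL_1(k)$ is not constant at its own depth. For
$\gamma=\mathrm{diag}(1,1+\varpi)$, the character of an unramified principal
series of $\GL_2(k)$ is not constant on the regular part of
$\gamma M_{s(\gamma)}$.
\end{rmk}

\begin{rmk}\label{rmk:nonconn}
Let $\bG$ be nonconnected, with $[G:G^\circ]$ prime to $p$. Averaging $\ell$
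over $G/G^\circ$ makes $\mexp$ equivariant under $G$, and
\S\ref{sec:descent} does not use connectedness. So the identity of
generalized functions in Theorem~\ref{thm:main} holds, with the same proof,
if $\bG^\circ$ and $\bM^\circ$ satisfy Hypothesis~\ref{hyp} and the
conclusions of Lemma~\ref{lem:tame} hold. Conditions of this last kind are
imposed in \cite[\S\S8--9]{AK}.
\end{rmk}

\section{Wild elements of classical groups}\label{sec:wild}

Let $k'$ be $k$ or a quadratic extension of $k$, and $V$ a
finite-dimensional $k'$-vector space. In this section, either $k'=k$ and
$\bG=\GL(V)$; or $p\neq2$ and $\bG$ is the identity component of the isometry
group of a nondegenerate symmetric or alternating form ($k'=k$) or hermitian
form ($k'\ne k$). Write $*$ for the adjoint involution. For $\GL(V)$,
disregard all mention of $*$ and of duality of norms. We take $\mexp(X)$ to be
$1+X$ for $\GL(V)$, and $(1+X/2)(1-X/2)^{-1}$ otherwise.

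Norms are written additively. For a norm $x$ on $V$ and an endomorphism $S$,
put $x(S)=\inf_v\bigl(x(Sv)-x(v)\bigr)$; this is concave in $x$. The building
$\BB(G)$ is the convex set of self-dual norms, and
$\fg_{x,t}=\{X\in\fg: x(X)\ge t\}$ \cite{BT,Lemaire}. Let $\tr$ be the trace
over $k$. The form $\tr(XY)$ identifies $\fg^*_{x,t}$ with $\fg_{x,t}$. For
$Z\in\fg_{x,-t}$, the coset of $Z$ is degenerate if and only if
$x(Z^N)>-Nt$, where $N=\dim_kV$. Write $\psi_Z$ for the character
$\mexp(U)\mapsto\psi(\tr ZU)$.

Let $\gamma\in G$ be any semisimple element. Then $V$ is an orthogonal sum of
spaces $V_i$ on which $\gamma$ has disjoint spectra, and such that
$F_i=k'[\gamma|_{V_i}]$ is a field or a product of two fields exchanged by
$*$. Accordingly $M^\circ=\prod M_i$. Each $M_i$ is a group of the above kind
over a finite separable extension of $k$, and it satisfies
Hypothesis~\ref{hyp} \emph{over that extension}. Its building consists of the
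self-dual $F_i$-norms on $V_i$, and $\fm_{i,x,t}$ is again defined by the
operator norm. Put $\fm_r=\prod_i\fm_{i,r}$.

Under the trace pairing, the norm on $F_i$ dual to $\nu$ is $\nu+\delta_i$. Here
$\delta_i=(d-e+1)\nu(\varpi)/e$, where $e$ is the ramification index and $d$ is
the exponent of the different. Thus $\delta_i\ge0$, with equality exactly when
$F_i$ is tame. As $k'/k$ is tame, one may use the trace to either field.

\begin{thm}\label{thm:wild}
Let $G$ be as above, and let $\gamma\in G$ be semisimple. Suppose that
$r>s(\gamma)$ and that $r>\rho(\pi)-\delta_i$ for all $i$. Then there are
constants $c_\OO$ such that \eqref{LCE} holds for all regular semisimple
$Y\in\fm_r$.
\end{thm}

We treat one factor of $M^\circ$ at a time. Call the chosen summand $V_1$, and
the sum of the others $V_2$. Write $F=F_1$, $\delta=\delta_1$, and
$\gamma_1=\gamma|_{V_1}$. Let $G_1$ and $G_2$ be the groups attached to $V_1$
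and $V_2$, and put $L=G_1\times G_2$. We will descend from $G$ to $L$, and then
from $G_1$ to $M_1$. We begin with the filtration for the second descent, in
which $\fq=\partial_{\gamma_1}\fg_1$.

\begin{lem}\label{lem:geom}
For $x\in\BB(M_1)$, there is a filtration $(\fg_1^t)$ compatible with $M_1$ for
which $\gamma_1$ is $s(\gamma)$-separated and
\[
\fg_{1,x,t+\delta}\subset\fg_1^t\subset\fg_{1,x,t},\qquad
\fg_1^t=\fm_{1,x,t}\oplus\fq^t=\fg_{1,x,t+\delta}+\fq^t .
\]
Every element of $\gamma_1G_1^r$ is $G_1^{0+}$-conjugate to an element of
$\gamma_1G_{1,x,r+\delta}$.
\end{lem}

\begin{proof}
Let $\tilde k/k$ be a finite Galois extension that splits $F$. Then
\[
\tilde k\otimes_kV_1=\bigoplus_{\sigma\colon F\to\tilde k}
\tilde k\otimes_{F,\sigma}V_1 .
\]
Give this space the direct sum $\tilde x$ of the norms obtained from $x$ by
extending scalars from $F$. Put $\fg_1^t=\{X\in\fg_1:\tilde x(X)\ge t\}$. The
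form on $V_1$ is the trace of an $F$-valued form, for which $x$ is self-dual up
to a constant. So $\tilde x$ is self-dual up to a constant too, and $*$
preserves its operator norm. The operator norm is submultiplicative, so the
required properties of $\mexp$ and of commutators follow from their power
series.

The operator $\Ad(\gamma_1)$ is a scalar on each block of
$\End(\tilde k\otimes V_1)$, and the blocks are orthogonal for $\tilde x$. This
gives $\fg_1^t=\fm_{1,x,t}\oplus\fq^t$, and shows that $\gamma_1$ is
$s(\gamma)$-separated. Since $\tilde x$ restricts to $x$ on $V_1$, we have
$\fg_1^t\subset\fg_{1,x,t}$.

The $k$-endomorphisms $S$ with $x(S)\ge t+\delta$ are spanned by the operators
$v\otimes(\tr_{F/k}\circ\phi)$, where $\phi\in\Hom_F(V_1,F)$ and
$x(v)+x(\phi)\ge t$. Such an operator has $\tilde x$-norm at least $t$. Thus
$\fg_{1,x,t+\delta}\subset\fg_1^t$.

The annihilator of $\fm_{1,x,t}$ in $\fm_1$, for $\psi(\tr XY)$, is
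$\fm_{1,x,(-t-\delta)+}$. This is also the annihilator in $\fm_1$ of
$\fg_{1,x,t+\delta}$. Hence the orthogonal projection of $\fg_{1,x,t+\delta}$ to
$\fm_1$ is $\fm_{1,x,t}$, and so $\fg_1^t=\fg_{1,x,t+\delta}+\fq^t$.

For the last statement, let $t\ge r$. By what we have just shown, an element of
$\gamma_1G_{1,x,r+\delta}G_1^t$ lies in $g\mexp(W)G_1^{t+}$ for some
$g\in\gamma_1G_{1,x,r+\delta}$ and $W\in\fq^t$. By Lemma~\ref{lem:conj}, it is
$G_1^{0+}$-conjugate into $gG_1^{t+}$. Starting from $t=r$, finitely many such
steps bring us to $t\ge r+\delta$, where $G_1^t\subset G_{1,x,r+\delta}$.
\end{proof}

\begin{lem}\label{lem:norm}
Let $\mathcal S$ be a finite set of endomorphisms of $V_2$, and
$c\colon\mathcal S\to\R$ a function, both stable under $*$ up to sign. Extend
$c$ additively to words in $\mathcal S$. Suppose that, for some norm $y$, the
quantity $y(w)-c(w)$ is bounded below on words. Then there is a self-dual norm
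$y'$ with $y'(S)\ge c(S)$ for all $S\in\mathcal S$.
\end{lem}

\begin{proof}
The formula $y_1(v)=\inf_w\bigl(y(wv)-c(w)\bigr)$, in which the empty word is
allowed, defines a norm that satisfies the inequalities. Its dual satisfies
them too. By concavity so does their midpoint, which is self-dual.
\end{proof}

Fix $\kappa$ with $s(\gamma)+\delta<\kappa<r+\delta$, and a $k'$-basis $(b_j)$ of
$F$ that is orthogonal for $\nu$. For $g\in G_2$, put
$\omega=\gamma_1\otimes g^{-1}\in F\otimes_{k'}\End(V_2)$. When the inverse
exists, write
\[
R=R(g)=(1-\omega)^{-1}=\sum_jb_j\otimes R_j .
\]
A norm $y\in\BB(G_2)$ gives a submultiplicative norm
$y(R)=\min_j\bigl(\nu(b_j)+y(R_j)\bigr)$ on this algebra. Call the pair $(y,g)$
\emph{good} if $R(g)$ exists and $y(R(g))\ge-\kappa$. Equivalently,
$y(R_j)\ge c_j:=-\kappa-\nu(b_j)$ for all $j$.

\begin{lem}\label{lem:good}
\begin{enumerate}
\item If $(y,g)$ is good and $u\in G_{2,y,\kappa+}$, then
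$y\bigl(R(gu)-R(g)\bigr)>-\kappa$. In particular, $(y,gu)$ is good.
\item If $(y,g)$ is good, $x\in\BB(M_1)$, and $g_1\in\gamma_1G_{1,x,\kappa+}$, then
$(g_1,g)\in L$ is $\kappa$-separated for the Moy--Prasad filtration of $\fg$ at
$x\oplus y$.
\item For $Y\in\fm_r$, the restriction $g$ of $\gamma\mexp(Y)$ to $V_2$ belongs to
a good pair.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from $R(gu)=R\,(1+(u-1)R)^{-1}u$.

For (2), the complement of $\Lie L$ consists of the off-diagonal blocks. It is
enough to treat $h=(\gamma_1,g)$. The operator $\partial_h^{-1}$ is
$X\mapsto\sum R_jXb_j$ on $\Hom(V_1,V_2)$, and $X\mapsto X-\sum b_jXR_j$ on
$\Hom(V_2,V_1)$. Both lower the norm by at most $\kappa$.

For (3), each eigenvalue of $\omega$ is an eigenvalue $\alpha\ne1$ of
$\Ad(\gamma)$ times a number $\beta$ with $\nu(\beta-1)\ge r>s(\gamma)$. So $R$
exists, and its eigenvalues have valuation at least $-s(\gamma)$. Let
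$(\check b_j)$ be the basis dual to $(b_j)$ under the trace. Then
$R_j=\tr_{F/k'}(\check b_jR)$ and $\nu(\check b_j)=-\nu(b_j)-\delta$. Hence the
eigenvalues of $R_j$, and of $R_j^*$, have valuation at least
$-s(\gamma)-\delta-\nu(b_j)>c_j$. These operators all lie in $k'[g]$, so they
commute. By the spectral radius formula, Lemma~\ref{lem:norm} applies to them,
with $c(R_j)=c(R_j^*)=c_j$.
\end{proof}

Let $\mathcal V$ be the set of $g\in G_2$ that belong to a good pair. It is open
and invariant. Put $\Theta_L=(\Theta_\pi)_L$. The point of the next result is
that $f_2$ may be concentrated on an arbitrarily small set.

\begin{propn}\label{prop:vanish}
Let $x\in\BB(M_1)$, $s'\ge r+\delta$, and $g_1\in\gamma_1G_{1,x,\kappa+}$. Let
$Z_1\in\fg_{1,x,-s'}$ have a nondegenerate coset, and put
$f_1=g_1\,\psi_{Z_1}e_{G_{1,x,s'}}$. Then $\Theta_L(f_1\otimes f_2)=0$ for every
test measure $f_2$ on $\mathcal V$.
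\end{propn}

\begin{proof}
Put $\vartheta(f_2)=\Theta_L(f_1\otimes f_2)$, and abbreviate $G_{2,y,t}$ to
$K_{y,t}$. Suppose that $\vartheta\ne0$. Then $\vartheta(g\,e_{K_{y,t+}})\ne0$
for some good pair $(y,g)$ and some $t\ge s'$.

We may take $t$ to be minimal. Indeed, take triples $(y_n,g_n,t_n)$ with $t_n$
tending to the infimum $t$. After conjugating and passing to a subsequence, we
have $y_n\to y$. For large $n$, the pair $(y,g_n)$ is good, because the values
of the norm $y$ are discrete. Also
$K_{y,t+}\subset K_{y_n,t_n+}\subset K_{y,t}$. So the infimum is attained at
$(y,g)$ for some $g\in g_nK_{y,t}$.

Expanding in characters of $K_{y,t}/K_{y,t+}$, we find $Z\in\fg_{2,y,-t}$ with
$\vartheta(\beta)\ne0$, where $\beta=g\,\psi_Ze_{K_{y,t}}$.

\emph{We have $t>s'$, and the coset of $Z$ is degenerate.}
Suppose that $t=s'$. Then $Z_1\oplus Z$ has a nondegenerate coset at
$x\oplus y$. Since $t>\kappa$ and $t>\rho(\pi)$, Lemma~\ref{lem:good}(2),
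Proposition~\ref{prop:descent}, and (M4) give $\vartheta(\beta)=0$. So $t>s'$.
Now $f_1$ is a combination of measures $g_1'e_{G_{1,x,t}}$ with
$g_1'\in\gamma_1G_{1,x,\kappa+}$. If the coset of $Z$ were nondegenerate, the
same argument would apply to $0\oplus Z$. Hence $y(Z^N)>-Nt$.

\emph{The element $Z$ commutes with each $R_j$ to leading order.}
Let $U\in\End(V_2)$ satisfy $y(U)\ge t-\kappa$ and $y(W)\ge t$, where
$W=U-g^{-1}Ug$. We claim that $\psi(\tr ZW)=1$. Replacing $U$ by its skew part
preserves the hypotheses and the value of $\tr ZW$, so we may assume that
$U\in\fg_2$. By Lemma~\ref{lem:conj}, conjugation by $\mexp(U)$ multiplies
$\beta$ by $\psi(\tr ZW)^{\pm1}$. The claim follows, since $\vartheta$ is
invariant and $\vartheta(\beta)\neq0$.

For $S\in\End(V_2)$, the relations $\omega R=R-1$ and $(1-R)\omega^{-1}=-R$ give
\[
RS(1-R)-\omega\,RS(1-R)\,\omega^{-1}=RS-SR .
\]
Suppose that $y(S)\ge t-c_j$, and let $U$ be the coefficient of $b_j$ in
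$RS(1-R)$. Then $y(U)\ge t-\kappa$, and $W=[R_j,S]$ satisfies $y(W)\ge t$. So
$\psi(\tr[Z,R_j]S)=1$ for all such $S$. Therefore
\[
y([Z,R_j])>c_j-t,\qquad y([Z,R_j^*])>c_j-t,
\]
the second inequality being the adjoint of the first.

\emph{We can lower $t$.}
Choose $\epsilon>0$ so that these inequalities, and $y(Z^N)>-Nt$, all hold with
margin $\epsilon$. Put $c(R_j)=c(R_j^*)=c_j$ and $c(Z)=-t+\epsilon/N$. In a word
$w$ with exactly $N$ letters $Z$, move those letters together. Every resulting
term contains either $Z^N$ or one of the commutators above, so $y(w)\ge c(w)$.
Cutting an arbitrary word into such words and a remainder gives
$y(w)\ge c(w)-\epsilon$.

By Lemma~\ref{lem:norm}, there is $y'\in\BB(G_2)$ with $y'(Z)>-t$ and
$y'(R)\ge-\kappa$. By concavity, we may take $y'$ as close to $y$ as we like.
Then $K_{y',t}\subset K_{y,t}$, and $\psi_Z$ is trivial on $K_{y',t}$. Thus
$\beta$ is a combination of measures $g'e_{K_{y',t}}$ with $g'\in gK_{y,t}$. By
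Lemma~\ref{lem:good}(1), each $(y',g')$ is good when $y'$ is close enough to $y$.
Since $K_{y',t}=K_{y',t'+}$ for some $t'$ with $s'\le t'<t$, this contradicts the
minimality of $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wild}]
Fix a test measure $f_2$ on $\mathcal V$, and put
$\Theta_1(f_1)=\Theta_L(f_1\otimes f_2)$. This is a $G_1$-invariant generalized
function. By Lemmas~\ref{lem:geom} and~\ref{lem:good}(2), its domain contains
$\gamma_1G_1^r$ for each $x\in\BB(M_1)$. We apply
Corollary~\ref{cor:criterion}, over the field of definition of $M_1$, to
\[
\vartheta(Y_1)=(\Theta_1)_{M_1}(\gamma_1\mexp(Y_1))\qquad(Y_1\in\fm_{1,r}).
\]
The choice of additive character affects neither the hypothesis of that
corollary nor the span of the $\hat\mu_\OO$.

Let $s\ge r$, $s'=s+\delta$, and $Y_1\in\fm_{1,x,r}$. A character of
$\fm_{1,x,s}/\fm_{1,x,s+}$ has the form $U\mapsto\psi(\tr Z_1U)$ with
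$Z_1\in\fm_{1,x,-s'}$. It is nondegenerate exactly when the leading term of $Z_1$
is not nilpotent on $V_1$, that is, when $Z_1$ has a nondegenerate coset in
$\fg_{1,x,-s'}$. Assume this. By Proposition~\ref{prop:descent}, for the
filtration of Lemma~\ref{lem:geom}, the integral that must vanish is a multiple
of
\[
\Theta_1\bigl(\gamma_1\mexp(Y_1)\,\psi_{Z_1}e_{G_1^s}\bigr).
\]
Since $G_{1,x,s'}\subset G_1^s$, the measure here is a combination of measures
$g_1\psi_{Z_1}e_{G_{1,x,s'}}$ with $g_1\in\gamma_1G_1^r$. The group
$G_1^{0+}\subset G_{1,x,0+}$ normalizes $G_{1,x,s'}$ and fixes $\psi_{Z_1}$ on it.
So, by Lemma~\ref{lem:geom}, we may assume that
$g_1\in\gamma_1G_{1,x,r+\delta}$. Each term then vanishes by
Proposition~\ref{prop:vanish}. Hence $\vartheta$ lies in the span of the
$\hat\mu_\OO$ for $M_1$.

Now fix regular semisimple $Y_i\in\fm_{i,r}$ for all the other factors. By
Lemma~\ref{lem:good}(3), they determine a point $g\in\mathcal V$. Let $f_2$ shrink
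to $g$. For regular semisimple $Y_1$, the element $\gamma\mexp(Y)$ is regular
semisimple, and $\vartheta(Y_1)$ is eventually equal to
$\Theta_\pi(\gamma\mexp(Y))$. A finite-dimensional space of functions is closed
under pointwise limits. So $\Theta_\pi(\gamma\mexp(Y))$, as a function of $Y_1$,
lies in the span of the $\hat\mu_\OO$ for $M_1$.

The same is true in each variable. The function therefore lies in the tensor
product of these spans, which is the span of the $\hat\mu_\OO$ for $M^\circ$.
\end{proof}

\section{Bad primes}

In bad characteristic, some finite reductive groups have cuspidal functions
supported on the regular unipotent classes; this is familiar from
\cite{Lusztig}. Unipotent orbital integrals cannot detect these functions.

\begin{thm}\label{thm:bad}
Suppose that $k$ has characteristic zero, that $\bG$ is split, simple, and
adjoint, and that $p$ is bad for $\bG$. Then there are a maximal torus $\bT$ and a
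linear combination $\Theta$ of irreducible depth-zero characters such that
$\Theta$ vanishes at all regular elements of $T$ near $1$, but not at some strongly
regular $h\in T\cap G_{0+}$.

Consequently, there is no $G$-equivariant homeomorphism $\mexp$, from a
neighborhood of $0$ in $\fg$ onto $G_{0+}$, for which the local character
expansions of all depth-zero representations hold on $G_{0+}$.
\end{thm}

\begin{proof}
Let $\bL$ be a minimal standard Levi subgroup for which $p$ is bad. Its adjoint
group $\bH$ has type $B_2$, $D_4$, or $G_2$ if $p=2$; type $G_2$, $F_4$, or $E_6$ if
$p=3$; and type $E_8$ if $p=5$. Let $K$ be the group of integral points of its
Chevalley model, and $\mathcal R$ the set of regular unipotent elements of
$\bH(\ff)$.

Modulo the center, the centralizer of a regular unipotent element is connected in
good characteristic. In bad characteristic, its identity component does not
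contain the element \cite[\S4]{Springer}. Levi subgroups of $\bH$ have connected
center. So, by Lang's theorem, $\mathcal R$ consists of more than one conjugacy
class, while each proper Levi subgroup of $\bH(\ff)$ has just one class of regular
unipotent elements.

Let $\mathcal C$ be the class of the product of the simple root elements
$x_\alpha(1)$, ordered so that roots in the same orbit under diagram automorphisms
are adjacent. The factors in one orbit commute, so $\mathcal C$ is stable under
pinned automorphisms. Put
\[
\phi=|\mathcal C|^{-1}[\mathcal C]-|\mathcal R|^{-1}[\mathcal R].
\]
This is a nonzero class function whose sum is zero. Each element of $\mathcal R$
lies in exactly one conjugate of a given parabolic subgroup $P$, so the sum of
$\phi$ over $P(\ff)$ is also zero. For proper $P$, the constant term of $\phi$ along
$P$ is supported on the single regular unipotent class of a Levi factor, so it
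vanishes. Thus $\phi$ is cuspidal.

Write $\phi=\sum a_\sigma\tr\sigma$, with the $\sigma$ irreducible and cuspidal. Let
$\pi_\sigma$ be the depth-zero supercuspidal representation of $H$ compactly induced
from the inflation of $\sigma$ to $K$ \cite{MP2}. Put
$\Theta'=\sum a_\sigma\Theta_{\pi_\sigma}$. Let $\dot\phi$ be the inflation of
$\phi$, extended by zero. For regular elliptic $h$, we have
\[
\Theta'(h)=\sum_{g\in H/K}\dot\phi(g^{-1}hg),
\]
which is an orbital integral of $\dot\phi$. The characters of inequivalent
supercuspidal representations are orthonormal on the elliptic set \cite{HC70}. So
$\Theta'(h)\neq0$ for some regular elliptic $h$. This $h$ lies in $H_{0+}$, because
the support of $\dot\phi$ does.

On the other hand, all unipotent orbital integrals of $\dot\phi$ vanish. A unipotent
element of $K$ with regular reduction is regular, so only regular classes could
contribute. As $\bH$ is split and adjoint, $H$ has just one such class. The integral
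over it is $f\mapsto\int_K\int_Uf(cuc^{-1})\,du\,dc$, where $U$ is the unipotent
radical of a Borel subgroup. On $\dot\phi$, this gives a multiple of
$\sum_{u\in U(\ff)}\phi(u)=0$. By Shalika's germ expansion \cite{Shalika}, $\Theta'$
vanishes at the regular elements near $1$ in each elliptic torus.

The center of $\bL$ is a split torus, so $L\to H$ and $L_{0+}\to H_{0+}$ are
surjective. Lift $h$ to $L_{0+}\subset G_{0+}$, and move it slightly so that it is
strongly regular in $G$. Let $\bT$ be its centralizer. Inflate $\Theta'$ to $L$ and
induce it parabolically to $G$. The result $\Theta$ is a combination of depth-zero
characters \cite{MP2}. Since $\bT$ is elliptic in $\bL$, van Dijk's formula \cite{vD}
gives, for regular $t\in T$,
\[
\Theta(t)=\bigl|\det(1-\Ad(t))|_{\fg/\Lie L}\bigr|^{-1/2}
\sum_{w\in N_G(L)/L}\Theta'(\lsup{w}t).
\]
Each $w$ acts on $H$ by the product of an inner automorphism and a pinned one, so it
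fixes $\Theta'$. This proves the first assertion.

Suppose that $\mexp$ is as in the second assertion, and put $Y=\mexp^{-1}(h)$. By
equivariance, $Y$ is a regular element of $\Lie T$. For large $n$, the elements
$\mexp(\varpi^{2n}Y)$ are regular in $T$, and they tend to $1$. Since
$\hat\mu_\OO(\varpi^2Y)=|\ff|^{\dim\OO}\hat\mu_\OO(Y)$, the expansions would give
\[
0=\Theta(\mexp(\varpi^{2n}Y))=\sum_\OO c_\OO\,|\ff|^{n\dim\OO}\hat\mu_\OO(Y)
\]
for all large $n$. The right side is a polynomial in $|\ff|^n$, so it also vanishes
for $n=0$. This contradicts $\Theta(h)\neq0$.
\end{proof}

\end{document}
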